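\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{uncor}{Corollary}
\theoremstyle{definition}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{exm}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\bCP}{\overline{\mathbb{CP}}{}^2}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\gens}[1]{\langle #1\rangle}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\sign}{sign}

\title[On Donaldson's theorem and nonpositive curvature]{On Donaldson's theorem over 4-manifolds of nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

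\begin{document}

\begin{abstract}
Let $M$ be a closed, oriented 4-manifold of nonpositive curvature. Let $X$ be a closed, smooth 4-manifold with a degree one map to $M$ that is an isomorphism on fundamental groups. We prove that the intersection form on $\pi_2(X)$, if definite, is diagonal over the group ring. There is no restriction on $b^+(M)$. It follows that $b^+(X)=b^+(M)$ only if $X$ is topologically $s$-cobordant to a blow-up of $M$, that smooth surgery fails for $M\# E_8\# E_8$, and that the large exotic $\R^4$'s of Donaldson and Freedman cover no manifold homotopy equivalent to $M$. The proof constructs, in a blow-up of the universal cover, hypersurfaces that an instanton cannot cross nontrivially without spending a fixed amount of energy.
\end{abstract}

\maketitle \setcounter{tocdepth}{1} \tableofcontents

\section{Introduction}

\subsection{Objectives}

Our main result (Theorem \ref{Thm_Main}) extends Donaldson's diagonalization theorem \cite{D1} from the trivial group to the fundamental group of any closed, oriented 4-manifold of nonpositive curvature. Examples are the torsion-free cocompact lattices acting on real and complex hyperbolic 4-space. For such lattices, Khan \cite{Khan} proved that the smooth surgery sequence of an oriented smooth 4-manifold is exact at the normal invariants. His argument starts from a smooth manifold and uses its self-equivalences. We take up the prior question of which homotopy types contain a smooth manifold at all. We answer it when the classifying map has degree one and the form on $\pi_2$ is definite. Indefinite forms are not treated.

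\subsection{Results}

Throughout, $M$ is a closed, connected, oriented, aspherical, smooth 4-manifold with fundamental group $\pi$. We call $M$ \textbf{nonpositively curved} if it has a Riemannian metric of nonpositive sectional curvature, or a smooth triangulation with a locally CAT(0) piecewise Euclidean metric. A \textbf{manifold over $M$} is a closed, connected, oriented, smooth 4-manifold $X$ with a degree one map $f:X\to M$ that is an isomorphism on $\pi_1$. It satisfies $b^+(X)\geq b^+(M)$, and $\pi_2(X)$ carries a $\Z[\pi]$-valued intersection form $\lambda_X$.

The first consequence describes the case of equality. With $S^4$ in place of $M$, it would be Donaldson's theorem.

\begin{uncor}[\ref{Cor_Blowup}]
Let $M$ be nonpositively curved and let $X$ be a manifold over $M$. The following are equivalent:
\begin{enumerate}
\item $b^+(X)=b^+(M)$;
\item $\lambda_X$ is negative definite;
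\item $\lambda_X$ is isometric over $\Z[\pi]$ to $k\gens{-1}$ for some $k\geq 0$.
\end{enumerate}
If they hold, then $X$ is topologically $s$-cobordant to $M\# k\bCP$.
\end{uncor}

The second concerns connected sums. Write $E_8$ for Freedman's closed, simply-connected manifold with the negative definite $E_8$ form \cite{Freedman}.

\begin{uncor}[\ref{Cor_Sum}]
Let $M$ be nonpositively curved, and let $N$ be a closed, simply-connected, topological 4-manifold with definite intersection form. Then $M\# N$ is homotopy equivalent to a closed smooth manifold if and only if that form is diagonal. In particular, $M\#E_8\#E_8$ has a smooth normal invariant with zero surgery obstruction, but none of its finite covers is homotopy equivalent to a closed smooth manifold.
\end{uncor}

The third concerns exotic universal covers. Say that a smoothing of $\R^4$ is of \textbf{definite type} if its end is diffeomorphic to the end of a smoothing of $N-\mathrm{pt}$, for some $N$ as above with non-diagonal form. The original large exotic $\R^4$'s are of this type \cite[\S9.4]{GS}.

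\begin{uncor}[\ref{Cor_Exotic}]
Let $X$ be a closed, smooth 4-manifold homotopy equivalent to a nonpositively curved $M$. No exotic $\R^4$ of definite type embeds smoothly in the universal cover of $X$. In particular, none covers $X$.
\end{uncor}

The proofs use Yu's property A for $\pi$. This is classical when $M$ is negatively curved, locally symmetric, or cubical. For the remaining $M$ we rely on the recent preprint \cite{Had}, which proves it for all CAT(0) groups.

\subsection{Techniques}

Earlier obstructions of this kind apply gauge theory to a closed manifold. Friedl, Hambleton, Melvin and Teichner \cite{FHMT} apply Donaldson's theorem to finite covers; as they point out, this needs a finite index subgroup without second homology. Fr\o yshov \cite{Fr2} and Nakamura \cite{Nak} use local coefficients, and so treat connected sums with $T^4$ and $T^2\times S^2$. Furuta's inequality \cite{Furuta} can also be applied to finite covers. All these methods need $b^+$ to be small. But a $d$-fold cover of a manifold over $M$, with any rank one coefficient system, has
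\[
b^+\geq \tfrac{d}{2}\bigl(\chi(M)+\sign(M)\bigr)-1 .
\]
This grows linearly in $d$ if $M$ is real hyperbolic, complex hyperbolic, or a product of hyperbolic surfaces.

We work on the universal cover, whose compact subsets do not see $b^+(M)$. The model is Taubes's theorem on periodic ends \cite{Taubes}, where the absence of flat connections keeps fractional amounts of energy from escaping. Kato \cite{Kato} extended that analysis to certain tree-like ends. For the manifolds just listed, the cover has an infinite-dimensional space of anti-self-dual $L^2$ harmonic forms, so energy is not quantized for any invariant metric.

We therefore change both the cover and its metric. Near each large metric sphere we trade handles, as in Browder's splitting argument \cite{Browder}, and blow up the double points of the core discs. This gives a rational homology sphere of bounded geometry (Section \ref{Sec_Split}). Definiteness implies that its trivial connection is isolated, uniformly in the radius. Hence a nontrivial flat limit on it costs a fixed amount of energy (Section \ref{Sec_Flat}). A related principle, without the uniformity, underlies the filtered instanton invariants of Daemi \cite{Daemi} and of Nozaki, Sato and Taniguchi \cite{NST}. Finally we stretch many of these hypersurfaces and run the argument of Fintushel and Stern \cite{FS}, with moduli spaces cut down by surfaces as in \cite{DK,Fr1} (Section \ref{Sec_Main}).

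\subsection{Language}\label{Sec_Language}

Let $X$ be a manifold over $M$. Write $Z$ and $H$ for the universal covers of $X$ and $M$, with invariant metrics and smooth triangulations. The lift $f:Z\to H$ is a quasi-isometry, which we use to compare positions in the two spaces. A \textbf{blow-up} is a connected sum with copies of $\bCP$, always taken in balls that miss the 3-skeleton of $Z$. Distances in a blow-up are measured in $Z$.

Our constructions depend on a large integer $R$ and are not equivariant. A family of objects on $Z$, indexed by $R$, has \textbf{finite type} if all of its members and their $\pi$-translates have only finitely many different restrictions to each compact set. The objects may be submanifolds, collections of arcs or discs, blow-up charts, or metrics and triangulations on a blow-up. General position, tubular neighborhoods, metrics and smooth triangulations can all be arranged with finite type, because the usual constructions proceed one chart at a time. Indeed, take an invariant atlas with finitely many orbits, and color it with finitely many colors so that charts of equal color are far apart. Treat one color at a time, and make the same choice in any two charts that see translates of the same picture. We always do this.

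A quantity is \textbf{bounded} if, for all sufficiently large $R$, it has an upper bound that may depend on earlier bounds but not on $R$ or on position. The letters $c,C$ denote such bounds, and \textbf{near} means at bounded distance. An edge path, simplicial disc, or integral simplicial chain or cochain is bounded if its diameter and its number of simplices, counted with multiplicity, are bounded. We often use the following observation. In a family of finite type, a bounded cycle or loop that can be filled within bounded distance has a bounded filling, since only finitely many such filling problems occur. A map of chain groups is bounded if it sends each simplex to a bounded chain near it. Such a map and its transpose have bounded operator norm for the $\ell^2$ norm $\|\cdot\|$.

\subsection{Invariants}\label{Sec_Invariants}

The module $\pi_2(X)=H_2(Z)$ is the surgery kernel of $f$. So it is finitely generated and stably free over $\Z[\pi]$, and $\lambda_X$ is nonsingular \cite[\S2]{Wall}. It becomes free after finitely many blow-ups of $X$. The coefficient of the identity in $\lambda_X$ is the ordinary intersection form on $H_2(Z)$. We call $\lambda_X$ \textbf{negative definite} if this integral form is. The case $\pi_2(X)=0$ is included.

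In a negative definite integral lattice $\Lambda$, possibly of infinite rank, write $|v|^2=-v\cdot v$. Call $\Lambda$ \textbf{standard} if it is generated by unit vectors. Unit vectors $v\neq\pm v'$ are orthogonal. Adding unit vectors as orthogonal summands does not affect whether $\Lambda$ is standard.

\begin{lem}\label{Lem_Lattice}
If $\Lambda$ is not standard, there is $e\in\Lambda-2\Lambda$ with $|e|^2\geq2$ and the following property. For every $\Lambda'=\Lambda\oplus k\gens{-1}$, the only vectors in $e+2\Lambda'$ of length at most $|e|$ are $\pm e$.
\end{lem}

\begin{proof}
By Bessel's inequality, each vector is orthogonal to all but finitely many unit vectors. So $\Lambda$ is the orthogonal sum of a standard lattice and a nonzero lattice $\Lambda_0$ without unit vectors. Let $e$ be a shortest nonzero vector of $\Lambda_0$. Suppose $e'\in e+2\Lambda'$ and $|e'|\leq|e|$, and let $e''$ be the component of $e'$ in $\Lambda_0$. The squared lengths of $(e\pm e'')/2\in\Lambda_0$ add up to at most $|e|^2$, so one of these vectors is zero. Thus $e''=\pm e$, and then $e'=e''$.
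\end{proof}

\section{Splitting after blow-up}\label{Sec_Split}

Curvature enters only through the next two conditions on $M$.

\begin{hyp}\label{Hyp_Spheres}
There is a proper Lipschitz function $r:H\to[0,\infty)$ with the following property. For each $w>0$ and all sufficiently large $R$, the level set $S_R=r^{-1}(R)$ is simply connected, and there is a retraction $r^{-1}[R-w,R+w]\to S_R$ that moves points a distance bounded in terms of $w$.
\end{hyp}

\begin{hyp}\label{Hyp_A}
The group $\pi$ has property A. Equivalently \cite[Thm.~1.2.4]{Willett}, for all $\ell,\alpha>0$ there are $D>0$ and unit vectors $\xi_g\in\ell^2(\pi)$, for $g\in\pi$, such that $\xi_g$ is supported within distance $D$ of $g$, and $\|\xi_g-\xi_{g'}\|\leq\alpha$ whenever $d(g,g')\leq\ell$.
\end{hyp}

\begin{lem}\label{Lem_NPC}
A nonpositively curved $M$ satisfies both hypotheses.
\end{lem}

\begin{proof}
Let $r$ be the distance from a point. In the Riemannian case, $S_R$ is a 3-sphere and radial projection is the required retraction. In the piecewise Euclidean case, $S_R$ is a 3-sphere and the geodesic contraction $S_R\to S_{R-w}$ is cell-like \cite[\S3b]{DJ}. On $r^{-1}[R,R+w]$ use geodesic contraction. The contraction $r^{-1}[R-w,R]\to S_{R-w}$ lifts approximately through the cell-like map to $S_R$, extending the identity of $S_R$. The lift moves points at most $2w+1$.

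Property A holds for hyperbolic groups \cite{Roe,Willett}, linear groups \cite{GHW} and cocompactly cubulated groups \cite{CN}. It holds for all CAT(0) groups by \cite{Had}.
\end{proof}

Scale $r$ so that it varies by at most $1$ on each simplex of $H$, and put $\rho=r\circ f$.

\begin{prop}\label{Prop_Split}
Assume Hypothesis \ref{Hyp_Spheres}. There are constants $c$ and $L\geq3$, and for all large $R$ a smoothly triangulated blow-up $Z'=Z_-\cup_\Sigma Z_+$ of $Z$, split along a closed, connected, smooth hypersurface $\Sigma$. These data have finite type and the following properties, where \textbf{short} means of length at most $L$.
\begin{enumerate}
\item $Z_-\supset\{\rho\leq R-c\}$ and $Z_+\supset\{\rho\geq R+c\}$, and all blow-ups lie between these two sets.
\item Vertices of $\Sigma$ at bounded distance are joined by a bounded edge path in $\Sigma$.
\item In the 1-skeleton of $\Sigma$, every loop is a product of conjugates of short loops. A bounded loop needs only boundedly many factors, all near it.
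\item Every bounded loop in $\Sigma$ bounds a bounded disc in $Z_-$ and one in $Z_+$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{First we choose a hypersurface.} Take a smooth partition of unity on $Z$ consisting of the translates of one compactly supported function. Add up those members whose support meets $\{\rho\leq R\}$. These sums have finite type, so they have a common regular value in $(0,1)$. The corresponding level set $Y$ splits $Z$ as in (1); triangulate it. By Hypothesis \ref{Hyp_Spheres}, each point of $Y$ is near $S_R$. Conversely, each point of $S_R$ is near both $S_{R-w}$ and $S_{R+w}$ for a fixed large $w$. It is therefore near both sides of $Y$, and so near $Y$.

\emph{Next we add tubes.} Any two points of $S_R$ are joined by a path in $S_R$. If they are at bounded distance, retracting a path in $H$ gives one of bounded diameter. Subdivide such paths finely and choose vertices of $Y$ near the division points. We find a constant $L_1$ such that any two vertices of $Y$ are joined by a sequence of vertices with steps at most $L_1$. The sequence has bounded diameter if its ends are at bounded distance.

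Join each pair of vertices at distance at most $L_1$ by an arc of bounded length, transverse to $Y$. Cut these arcs where they meet $Y$, and perturb the pieces to be disjoint and properly embedded in one side or the other. Transfer a thin tubular neighborhood of each piece to the opposite side, and round corners. The new hypersurface, still called $Y$, is connected and satisfies (2).

\emph{Now consider an edge loop $\gamma$ in $Y$.} Choose a point of $S_R$ near each of its vertices, and join consecutive points by paths of bounded diameter in $S_R$. The resulting loop bounds a disc in $S_R$. If $\gamma$ is bounded, we get a disc of bounded diameter by filling in $H$ and retracting. Subdivide the disc finely, move each vertex to a nearby vertex of $Y$, and replace each edge by a bounded path in $Y$, using (2). This writes $\gamma$ as a product of conjugates of loops whose diameters are bounded independently of $\gamma$. Each of those lies in a connected subgraph with boundedly many edges. Hence there is a constant $L_2$ such that $\gamma$ is a product of conjugates of loops of length at most $L_2$. If $\gamma$ is bounded, this takes place within bounded distance.

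\emph{Finally we trade 2-handles.} Each loop of length at most $L_2$ in $Y$ bounds a bounded disc in $Z$. Put these discs in general position. They are then immersed and transverse to $Y$, their double points miss $Y$, and they meet $Y$ in a link $\mathcal{L}$ that includes their boundaries. Blow up the double points. This is possible for either sign, since two transverse unoriented planes are the coordinate axes in some oriented complex chart. The discs are now disjointly embedded. Let $Y^\circ$ be the exterior of $\mathcal{L}$ in $Y$.

On each disc choose an innermost circle of $\mathcal{L}$. It bounds a subdisc $\Delta$ properly embedded in one side. Blow up an interior point of $\Delta$ and replace $\Delta$ by its proper transform. The exceptional sphere lies in the same side and meets $\Delta$ once. Now transfer a thin neighborhood $\Delta\times D^2$ to the other side. This is a Dehn surgery on the hypersurface along $\partial\Delta$, supported away from $Y^\circ$. If $\Delta$ was the whole disc, discard it. Otherwise the disc meets the new hypersurface in one circle fewer. Repeat until no discs remain, which takes boundedly many rounds. Call the result $Z'=Z_-\cup_\Sigma Z_+$. Properties (1) and (2) persist.

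After a transfer, the meridian of $\partial\Delta$ is null-homotopic on both sides: it bounds the cocore on one side and the punctured exceptional sphere on the other. A longitude of $\partial\Delta$ bounds a disc in the new hypersurface. Moreover, a loop of $Y^\circ$ that is null-homotopic in one side remains so after later transfers. Indeed, the null-homotopy can be made to meet each removed $\Delta\times D^2$ in normal discs, and we replace these by punctured exceptional spheres. All of this happens within bounded distance. So every meridian and longitude of $\mathcal{L}$ is null-homotopic within bounded distance in both $Z_-$ and $Z_+$.

Any loop in $\Sigma$ can be pushed into $Y^\circ$. In $Y$ it is homotopic to a product of conjugates of components of $\mathcal{L}$. Making the homotopy transverse to $\mathcal{L}$, we see that in $Y^\circ$ it is a product of conjugates of meridians and longitudes. For a bounded loop this takes place within bounded distance. Finite type now gives (3) and (4).
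\end{proof}

\section{Almost flat connections}\label{Sec_Flat}

In this section we assume Hypotheses \ref{Hyp_Spheres} and \ref{Hyp_A}, that $\pi_2(X)$ is free, and that $\lambda_X$ is negative definite. Numbers (1)--(4) refer to Proposition \ref{Prop_Split}.

The translates of a basis of $\pi_2(X)$, together with the exceptional spheres, give a basis of $H_2(Z')$. Represent it by bounded cycles $z_i$, boundedly many near any point. Let $G$ be their intersection matrix. Since $\lambda_X$ is nonsingular over $\Z[\pi]$, the dual basis is also represented by bounded cycles. Their Poincar\'e duals are bounded cocycles $u_i$, near $z_i$, with $u_i(z_j)=\delta_{ij}$. The cup product matrix of the $u_i$ is $G^{-1}$. On $\ell^2$, the operator $G$ is invertible, negative, and of bounded norm. Hence, for finitely supported real $\phi=(\phi_i)$,
\begin{equation}\label{Eqn_Definite}
\|\phi\|^2\leq C\,\bigl|\gens{u\cup u,[Z']}\bigr|,\qquad\text{where } u=\textstyle\sum_i\phi_iu_i .
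\end{equation}
Furthermore, for every bounded 2-cycle $z$,
\begin{equation}\label{Eqn_Expand}
z-\textstyle\sum_iu_i(z)z_i\ \text{ is the boundary of a bounded chain.}
\end{equation}
Indeed, this cycle is null-homologous. In $Z$ a bounded null-homologous cycle bounds within bounded distance, by cocompactness. Blowing up a region only adds its exceptional classes to its homology, so the same holds in $Z'$.

The next estimate says that a class is controlled by its values on bounded cycles that do not cross $\Sigma$.

\begin{prop}\label{Prop_Sides}
There are bounded maps $\zeta_\pm$ from the 2-chains of $Z_\pm$ to the 2-cycles of $Z_\pm$ such that, for $\phi$ and $u$ as in \eqref{Eqn_Definite},
\[
\|\phi\|\leq C\bigl(\|u\circ\zeta_-\|+\|u\circ\zeta_+\|\bigr).
\]
\end{prop}

\begin{proof}
Since $f$ has degree one, there is an equivariant Umkehr chain map $C_*(H)\to C_*(Z)$ that preserves augmentation. The 3-skeleton of $Z$ lies in $Z'$, so simplicial approximation gives a bounded chain map $s:C_{\leq3}(H)\to C_{\leq3}(Z')$. Each $u_i\circ s$ is a bounded cocycle on $H$, and $H^2_c(H)=0$. Thus $u_i\circ s=\delta q_i$ for a bounded cochain $q_i$ near $z_i$. Put $q=\sum\phi_iq_i$.

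Let $R'$ be within a bounded amount of $R$. A bounded reduced cycle of $H$ in $\{r\geq R'\}$ bounds a bounded chain in $\{r\geq R'-1\}$. To see this, fill it in $H$, retract the part of the filling below $R'$ onto $S_{R'}$, and approximate simplicially. Fix $w$, and send each vertex of $Z_+$ to a nearby vertex of $H$ with $r\geq R+w$. Filling inductively, we extend this to a bounded chain map
\[
k_+:C_{\leq2}(Z_+)\longrightarrow C_{\leq2}(H)
\]
with image in $\{r\geq R+w-2\}$. In the same way define $k_-$ on $Z_-$, with image in $\{r\leq R-w+2\}$. The map $s$ does not depend on $w$. So by (1) we can choose $w$ such that $sk_\pm$ takes values in $C_*(Z_\pm)$.

A bounded reduced cycle of dimension 0 or 1 in $Z_\pm$ bounds a bounded chain in $Z_\pm$. Indeed, it bounds one in $Z'$, and by (2) or (4) we can replace the part lying in the other side. Hence there are bounded maps $h_\pm:C_j(Z_\pm)\to C_{j+1}(Z_\pm)$, for $j=0,1$, with $\partial h_\pm+h_\pm\partial=1-sk_\pm$ in these degrees. On 2-chains define
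\[
\zeta_\pm=1-sk_\pm-h_\pm\partial .
\]
Then $\partial\zeta_\pm=0$. Put $\nu_\pm=u\circ\zeta_\pm$ and $\beta_\pm=q\circ k_\pm+u\circ h_\pm$. These cochains have finite support, and
\[
u|_{Z_\pm}=\nu_\pm+\delta\beta_\pm,\qquad \|u\|+\|\beta_\pm\|\leq C\|\phi\| .
\]
On $\Sigma=\partial Z_-$ put $\beta=\beta_--\beta_+$, so that $\delta\beta=\nu_+-\nu_-$. By Stokes' formula,
\begin{align*}
\gens{u\cup u,[Z']}&=\gens{\nu_-\cup u,[Z_-]}+\gens{\nu_+\cup u,[Z_+]}+\gens{\beta\cup u,[\Sigma]},\\
\gens{\beta\cup u,[\Sigma]}&=\gens{\beta\cup\nu_-,[\Sigma]}+\gens{(\nu_+-\nu_-)\cup\beta_-,[\Sigma]}.
\end{align*}
Therefore $|\gens{u\cup u,[Z']}|\leq C\|\phi\|(\|\nu_-\|+\|\nu_+\|)$. Combine this with \eqref{Eqn_Definite}.
\end{proof}

For a nonnegative function $P$ on the vertices of $\Sigma$, let $P^*(v)$ denote its maximum over a ball of bounded radius about $v$. The radius may increase from one formula to the next. Bounded geometry gives $\|P^*\|\leq C\|P\|$. For a real function $\psi$, let $\nabla\psi(v)$ denote the maximum of $|\psi(v')-\psi(v)|$ over such a ball.

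\begin{lem}\label{Lem_Linear}
Let $a$ be a 1-cochain on $\Sigma$ with values in a Euclidean space. Let $P(v)$ be the maximum of $|a(\gamma)|$ over the short loops $\gamma$ at $v$. Let $Q(v)$ be the maximum of $|\delta a|$ over the triangles of $\Sigma$ at $v$. Then, for every real function $\psi$ on the vertices,
\[
\|\psi P\|\leq C\bigl(\|\psi Q^*\|+\|(\nabla\psi)P^*\|\bigr).
\]
\end{lem}

\begin{proof}
For a 2-cycle $z$ of $Z'$, let $\partial_\Sigma z$ be the boundary of the part of $z$ that lies in $Z_-$. It is a 1-cycle of $\Sigma$. If $z$ is bounded and lies in one side, then $\partial_\Sigma z$ bounds a bounded chain in $\Sigma$. This applies in particular to the boundary of a 3-simplex.

Put $t_i=a(\partial_\Sigma z_i)$. If $z_i$ meets $\Sigma$, choose a vertex $v_i$ of $\Sigma$ near it and put $\phi_i=\psi(v_i)t_i$. Otherwise $t_i=0$, and we put $\phi_i=0$. By (3), $|t_i|\leq CP^*(v_i)$. Let $z$ be a bounded 2-cycle near a vertex $v$ of $\Sigma$. By \eqref{Eqn_Expand},
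\[
\bigl|a(\partial_\Sigma z)-\textstyle\sum_iu_i(z)t_i\bigr|\leq CQ^*(v).
\]
Multiply by $\psi(v)$. With $u=\sum\phi_iu_i$ and $J=|\psi|Q^*+(\nabla\psi)P^*$, we obtain
\begin{equation}\label{Eqn_Compare}
\bigl|\psi(v)\,a(\partial_\Sigma z)-u(z)\bigr|\leq CJ(v).
\end{equation}

First take $z=\zeta_\pm(\sigma)$ for a triangle $\sigma$. If $\sigma$ is far from $\Sigma$, then $u(z)=0$. Otherwise $z$ is near some $v$ and lies in one side, so \eqref{Eqn_Compare} gives $|u(z)|\leq CJ(v)$. Proposition \ref{Prop_Sides}, applied to each coordinate, now yields $\|\phi\|\leq C\|J\|$.

Next let $\gamma$ be a short loop at $v$, and take for $z$ the difference of the two discs in (4). Then $\partial_\Sigma z-\gamma$ bounds a bounded chain in $\Sigma$. So \eqref{Eqn_Compare} bounds $|\psi(v)a(\gamma)|$ by $CJ(v)$ plus $C$ times the sum of the $|\phi_i|$ with $z_i$ near $v$. Square and sum over $v$.
\end{proof}

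For an $\SU(2)$ connection on $\Sigma$, let $\eta(v)$ be the maximum of $|\Hol(\gamma)-1|$ over the short loops $\gamma$ at $v$, in the operator norm. Let $\omega(v)$ be the same maximum over the boundaries of triangles at $v$.

\begin{prop}\label{Prop_Rigid}
There are $\varepsilon_0>0$ and $C$, independent of $R$, such that
\[
\max\eta\leq\varepsilon_0\quad\Longrightarrow\quad\|\eta\|\leq C\|\omega\| .
\]
In particular, a flat connection with $\max\eta\leq\varepsilon_0$ is trivial, and $\Sigma$ is a rational homology sphere.
\end{prop}

\begin{proof}
Assign to each vertex $v$ a nearby element $g(v)\in\pi$. Apply Hypothesis \ref{Hyp_A} with a small $\alpha$, and with $\ell$ large enough for the balls that define $\nabla$ in Lemma \ref{Lem_Linear}. The functions $\psi_p(v)=|\xi_{g(v)}(p)|$, for $p\in\pi$, satisfy
\begin{equation}\label{Eqn_Partition}
\textstyle\sum_p\psi_p^2=1,\qquad \sum_p(\nabla\psi_p)^2\leq C\alpha^2 .
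\end{equation}
Their supports have diameter bounded in terms of $\alpha$. Below, $C_\alpha$ denotes a bound that may depend on $\alpha$, and $\eta^{**}$ denotes a maximum over a ball whose radius may depend on $\alpha$.

For each nonzero $\psi_p$, choose a root vertex in its support and a spanning tree of shortest edge paths from the root. Choose a gauge in which parallel transport along the tree is trivial. Let $g_e\in\SU(2)$ be the transport along an oriented edge $e$, and define an $\mathfrak{su}(2)$-valued cochain by $a_p(e)=(g_e-g_e^{-1})/2$.

Suppose $v$ is near the support of $\psi_p$ and $e$ is near $v$. By (2), $g_e$ is the holonomy of a loop of length at most $C_\alpha$. So $|g_e-1|\leq C_\alpha\eta^{**}(v)$ by (3). Expanding the product of the $g_e$ around a short loop $\gamma$ at $v$ gives
\[
|\Hol(\gamma)-1-a_p(\gamma)|\leq C_\alpha\,\eta^{**}(v)^2 .
\]
Thus, near the support of $\psi_p$, the functions $P$ and $Q$ of $a_p$ differ from $\eta$ and $\omega$ by at most $C_\alpha(\eta^{**})^2$. Apply Lemma \ref{Lem_Linear} to $a_p$ and $\psi_p$, square, and sum over $p$. By \eqref{Eqn_Partition},
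\[
\|\eta\|^2\leq C\|\omega\|^2+C\alpha^2\|\eta\|^2+C_\alpha(\max\eta)^2\|\eta\|^2,
\]
where $C$ does not depend on $\alpha$. Choose $\alpha$, and then $\varepsilon_0$, so that each of the last two terms is at most $\|\eta\|^2/4$. This proves the implication.

A flat connection has $\omega=0$. If $\max\eta\leq\varepsilon_0$, then $\eta=0$, and the connection is trivial by (3). If $b_1(\Sigma)$ were positive, a small abelian representation would contradict this.
\end{proof}

Give $Z'$ a metric of finite type that is a product near $\Sigma$ and equals the invariant metric away from a bounded neighborhood of $\Sigma$. Let $K\subset Z_-$ be a neighborhood of $\Sigma$ of bounded width. Take it wide enough to contain the unit neighborhoods in $Z_-$ of the discs that (4) provides for the short loops. For $0<t\leq\infty$, the \textbf{barrier} of length $t$ is $K$ with a product neck $\Sigma\times[0,t)$ attached. The \textbf{energy} of a connection is $(8\pi^2)^{-1}\int|F|^2$, normalized so that the basic instanton has energy $1$.

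\begin{prop}\label{Prop_Barrier}
There is $\varepsilon>0$, independent of $R$, with the following property. Every anti-self-dual $\SU(2)$ connection of energy at most $\varepsilon$ on the barrier of infinite length is asymptotic to the trivial connection on $\Sigma$.
\end{prop}

\begin{proof}
The barriers have uniformly bounded geometry. For small $\varepsilon$, Uhlenbeck's estimate \cite[\S4.4]{DK} therefore bounds $|F|^2$ at a point by $C$ times the energy in a ball of fixed small radius about it. Let $\eta_t$ and $\omega_t$ belong to the restriction of the connection to $\Sigma\times\{t\}$. The holonomy around a disc differs from $1$ by at most $C$ times the integral of $|F|$ over the disc. Apply this to the discs in $K$, and to the triangles in each slice. We get
\[
\max\eta_0\leq C\sqrt{\varepsilon},\qquad \|\omega_t\|\leq C\sqrt{\varepsilon}\quad\text{for all }t\geq0 .
\]
By Proposition \ref{Prop_Rigid}, the inequality $\max\eta_t\leq\varepsilon_0$ implies $\max\eta_t\leq\|\eta_t\|\leq C\sqrt{\varepsilon}$. Choose $\varepsilon$ so that these bounds are below $\varepsilon_0/2$. By continuity in $t$, we have $\max\eta_t\leq\varepsilon_0/2$ for all $t$.

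The energy is finite, so every sequence of slices going to infinity has a subsequence converging, up to gauge, to a flat connection. That limit is trivial by Proposition \ref{Prop_Rigid}. Since $H^1(\Sigma;\R)=0$, the convergence is exponential \cite[Ch.~4]{D2}.
\end{proof}

\section{Definite forms for 4-manifolds}\label{Sec_Main}

The first part of the main theorem is the analogue of Donaldson's theorem. The second is the analogue of Taubes's theorem, for an end modeled on $\wt X$.

\begin{thm}\label{Thm_Main}
Suppose $M$ satisfies Hypotheses \ref{Hyp_Spheres} and \ref{Hyp_A}; for instance, suppose $M$ is nonpositively curved. Let $X$ be a manifold over $M$ with $\lambda_X$ negative definite.
\begin{enumerate}
\item The form $\lambda_X$ is isometric over $\Z[\pi]$ to $k\gens{-1}$ for some $k\geq0$.
\item Let $W$ be a simply-connected, oriented, smooth 4-manifold that is diffeomorphic to $\wt X$ outside compact sets, preserving orientation. If the intersection form on $H_2(W)$ is negative definite, then it is standard.
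\end{enumerate}
\end{thm}

\begin{cor}\label{Cor_Blowup}
Let $M$ be nonpositively curved and let $X$ be a manifold over $M$. The following are equivalent:
\begin{enumerate}
\item $b^+(X)=b^+(M)$;
\item $\lambda_X$ is negative definite;
\item $\lambda_X$ is isometric over $\Z[\pi]$ to $k\gens{-1}$ for some $k\geq 0$.
\end{enumerate}
If they hold, then $X$ is topologically $s$-cobordant to $M\# k\bCP$.
\end{cor}

\begin{cor}\label{Cor_Sum}
Let $M$ be nonpositively curved, and let $N$ be a closed, simply-connected, topological 4-manifold with definite intersection form. Then $M\# N$ is homotopy equivalent to a closed smooth manifold if and only if that form is diagonal. In particular, $M\#E_8\#E_8$ has a smooth normal invariant with zero surgery obstruction, but none of its finite covers is homotopy equivalent to a closed smooth manifold.
\end{cor}

\begin{exm}
Let $M$ be a product of two surfaces of genus at least three. A $d$-fold cover of $M\#E_8\#E_8$ is spin, has zero Kirby--Siebenmann invariant, and has $|\sign|=16d$ and $b_2\geq32d-2$. So every finite cover satisfies the $11/8$ inequality, yet none is smoothable. The ratio $b_2/|\sign|$ tends to infinity with the genus, uniformly over all covers.
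\end{exm}

\begin{cor}\label{Cor_Exotic}
Let $X$ be a closed, smooth 4-manifold homotopy equivalent to a nonpositively curved $M$. No exotic $\R^4$ of definite type embeds smoothly in the universal cover of $X$. In particular, none covers $X$.
\end{cor}

\begin{rem}
The theorem is false for nonpositively curved homology manifolds. Davis and Januszkiewicz \cite[\S5a]{DJ} construct one whose only singular point has the Poincar\'e sphere as its link. Replace the cone there by the $E_8$ plumbing. The result is a closed smooth manifold with a degree one $\pi_1$-isomorphism to the homology manifold, and its form on $\pi_2$ is extended from $E_8$. In this example the level sets $S_R$ are not simply connected.
\end{rem}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{Thm_Main}(2)]
Blow up $X$ until $\pi_2(X)$ is free, and blow up the end of $W$ correspondingly. Suppose that $H_2(W)$ is not standard. Choose $e\in H_2(W)$ as in Lemma \ref{Lem_Lattice}, and put $m=|e|^2\geq2$.

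\emph{We begin with the topology.} For large $R$, the construction of Proposition \ref{Prop_Split} takes place in the end of $W$. It can be performed simultaneously for finitely many widely spaced radii. Let $W'$ be the resulting blow-up, and let $V$ be the compact region bounded by one of the hypersurfaces $\Sigma$. By (3) and (4) of that proposition, $\pi_1(\Sigma)$ maps trivially to both sides. By van Kampen's theorem, $V$ and $W'-V$ are simply connected. Since $\Sigma$ is a rational homology sphere, the form on $H_2(V)$ is nondegenerate. So $H_2(V)$ injects into $H_2(W')$ and is negative definite.

If $V$ is large enough to carry $e$, then $e$ is nonzero in
\[
H_2(V;\Z_2)\cong H^2(W',W'-V;\Z_2).
\]
This group injects into $H^2(W';\Z_2)$, because $W'-V$ is simply connected. Hence $e\cdot x$ is odd for some $x\in H_2(W')$. Dropping the new exceptional classes, we may take $x\in H_2(W)$.

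Represent $x$ by embedded surfaces $T_1,\dots,T_{m-2}$, with tubular neighborhoods $U_i$ no three of which meet. Let $V_0\subset W$ be a compact region that contains the $U_i$ and a surface representing $e$. Take $\varepsilon$ from Proposition \ref{Prop_Barrier}, and fix an integer $n$ with
\[
n\varepsilon>m/4 .
\]
Now choose $n$ widely spaced radii beyond $V_0$. This gives regions $V_0\subset V_1\subset\dots\subset V_n\subset W'$, with boundaries $\Sigma_1,\dots,\Sigma_n$ and disjoint barriers. Let $V_j^*$ be $V_j$ with an infinite cylindrical end.

\emph{Next we recall the moduli spaces.} Fix a $\mathrm{U}(2)$ bundle on $W'$ with first Chern class dual to $e$. Fix a connection on its determinant, trivialized outside $V_0$. An \textbf{instanton} is a connection with this determinant whose trace-free curvature is anti-self-dual. Its energy is that of the trace-free curvature. Outside $V_0$ it is an anti-self-dual $\SU(2)$ connection. Let $\cM_\kappa(V_j)$ be the moduli space of instantons on $V_j^*$ that have energy $\kappa$ and are asymptotic to the trivial connection. Recall that $V_j$ is simply connected and negative definite, and that $H^1(\Sigma_j;\R)=0$. We therefore have the following standard facts \cite[\S\S4.2--4.4, 5.1--5.2]{DK}, \cite[Chs.~3--4]{D2}; compare \cite[\S4]{Fr1}.
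\begin{enumerate}
\item[(a)] The energy lies in $m/4+\Z$. After a small perturbation of the metric in any given ball, the irreducible part of every $\cM_\kappa(V_j)$ is regular, of dimension $8\kappa-3$. (One ball suffices by unique continuation.)
\item[(b)] The reducibles in $\cM_\kappa(V_j)$ correspond to the pairs $\pm v$ with $v\in e+2H_2(V_j)$ and $|v|^2=4\kappa$. By Lemma \ref{Lem_Lattice}, there are none for $\kappa<m/4$, and there is exactly one for $\kappa=m/4$.
\item[(c)] Irreducible instantons are irreducible on each $U_i$. The space of irreducible connections on $U_i$, modulo gauge, carries a Hermitian line bundle with first Chern class $2\mu(x)$. Sections $s_i$ of these bundles can be perturbed, by uniformly small amounts, so that every subset of them cuts all the irreducible moduli spaces on $V_j^*$ transversely.
\end{enumerate}

\emph{We claim that a barrier of small energy prevents any loss of energy.} Fix $j$, and suppose the metric on $V_j^*$ and the sections $s_i$ are generic as in (a) and (c). Let $A_k$ be instantons on $V_j\cup(\Sigma_j\times[0,\tau_k))$, where $\tau_k\to\infty$; the value $\tau_k=\infty$ is allowed. Assume that:
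\begin{itemize}
\item $A_k$ has energy at most $m/4$;
\item $A_k$ has energy at most $\varepsilon$ on the $j$th barrier;
\item $A_k|_{U_i}$ is irreducible and is a zero of a section $s_i^k$, where $s_i^k\to s_i$ uniformly.
\end{itemize}
The claim is that a subsequence converges on compact sets, up to gauge, to an element of $\cM_{m/4}(V_j)$.

By Uhlenbeck compactness, a subsequence converges away from $l\geq0$ points to an instanton $A$ on $V_j^*$ of energy at most $m/4-l$. By Proposition \ref{Prop_Barrier}, $A$ is asymptotic to the trivial connection. So its energy is $m/4-d$ for an integer $d\geq l$. Suppose $d\geq1$. Then $A$ is irreducible by (b). Each of the $l$ points lies in at most two of the $U_i$, so $A$ is a zero of at least $m-2-2l$ of the sections. Thus it lies in a transversely cut out space of dimension at most
\[
(2m-3-8d)-2(m-2-2l)\leq 1-4d<0 .
\]
This is impossible. So $d=l=0$, which proves the claim.

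Arguing by contradiction from the claim, we obtain $t_j<\infty$ and $\delta_j>0$ with the following property.
\begin{enumerate}
\item[$(*_j)$] Suppose an instanton on $V_j\cup(\Sigma_j\times[0,t_j))$ has energy at most $\varepsilon$ on the $j$th barrier. Suppose its restrictions to the $U_i$ are irreducible and are zeros of sections within $\delta_j$ of the $s_i$. Then its energy exceeds $m/4-\varepsilon$.
\end{enumerate}

\emph{Now we choose the metric inductively.} Make the metric on $V_1^*$ and the sections generic, and obtain $t_1$ and $\delta_1$. Insert a neck of length $t_1$ at $\Sigma_1$. Make the metric on $V_2^*$ generic by a perturbation in $V_2-V_1$, make the sections generic for $V_2^*$, and obtain $t_2$ and $\delta_2$. Continue up to $V_n^*$. All perturbations of the metric are made away from the barriers. All perturbations of the sections after stage $j$ are chosen to add up to less than $\delta_j$. Thus $(*_j)$ applies to the final metric and sections for every $j<n$.

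Let $\cM'$ be the common zero set of the sections in the irreducible part of $\cM_{m/4}(V_n)$. It is a manifold of dimension $(2m-3)-2(m-2)=1$. Since $n\varepsilon>m/4$, each $A\in\cM'$ has energy at most $\varepsilon$ on some barrier, say the $j$th. If $j<n$, then $(*_j)$ shows that $A$ has energy less than $\varepsilon$ beyond the $j$th neck. In all cases, $A$ has energy at most $\varepsilon$ on the last barrier. So the claim, with $j=n$, applies to every sequence in $\cM'$. Convergence on compact sets without loss of energy is convergence in the moduli space. Therefore $\cM'$ is compact outside every open neighborhood of the unique reducible.

\emph{It remains to count ends at the reducible.} Since $b_1(V_n)=b^+(V_n)=0$, the Kuranishi model there is the quotient by $S^1$ of the zero set of an equivariant map $\mathbb{C}^{m-1+q}\to\mathbb{C}^q$, for some $q\geq0$. The irreducibles are regular. So the link, at a generic small radius, is the transverse zero set of a section of $\mathcal{O}(1)^{\oplus q}$ on $\CP^{m-2+q}$. The class $2\mu(x)$ restricts to $\pm(e\cdot x)$ times the hyperplane class \cite[\S5.1]{DK}. Hence the number of points in which $\cM'$ meets a generic link is congruent modulo 2 to $(e\cdot x)^{m-2}$, which is odd. These points form the boundary of a compact 1-manifold, a contradiction.
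\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_Main}(1)]
By part (2) with $W=\wt X$, the unit vectors form, up to sign, an orthogonal $\Z$-basis of $\pi_2(X)$. The group $\pi$ permutes the pairs $\pm v$. Since $\pi_2(X)$ is a submodule of a free $\Z[\pi]$-module, the stabilizers are finite, and so they are trivial. Representatives of the orbits therefore form a $\Z[\pi]$-basis in which $\lambda_X$ is a sum of copies of $\gens{-1}$. This basis is finite because $\pi_2(X)$ is finitely generated.
\end{proof}

\subsection{Proofs of the corollaries}

By Lemma \ref{Lem_NPC}, Theorem \ref{Thm_Main} applies to a nonpositively curved $M$ with either orientation.

\begin{proof}[Proof of Corollary \ref{Cor_Blowup}]
The map $f$ splits the second homology of $X$ orthogonally into that of $M$ and the surgery kernel \cite[\S2]{Wall}. This holds with real coefficients and with $\ell^2(\pi)$ coefficients. In particular (3) implies (1). Theorem \ref{Thm_Main} shows that (2) implies (3).

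Assume (1). Blowing up affects neither (1) nor (2), so we may assume that $\pi_2(X)$ is free, of rank $k$. Then $\sign(X)-\sign(M)=-k$. By Atiyah's theorem \cite{Atiyah}, the $L^2$-signatures of $X$ and $M$ equal their signatures. So $\lambda_X$ has $L^2$-signature $-k$ on $\ell^2(\pi)^k$. Being invertible, it is negative definite, which is (2).

Kasprowski and Land \cite[Thm.~1.1]{KL} prove the following when $\pi$ satisfies the Farrell--Jones conjectures. Two closed 4-manifolds with fundamental group $\pi$ and degree one classifying maps are topologically $s$-cobordant if their equivariant intersection forms are isometric and their Kirby--Siebenmann invariants agree. The conjectures hold for CAT(0) groups \cite{BL,Wegner}. Apply this to the smooth manifolds $X$ and $M\#k\bCP$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor_Sum}]
Reversing both orientations if necessary, assume that $N$ is negative definite. If its form is diagonal, then $M\#N\simeq M\#k\bCP$. Conversely, a closed smooth $X\simeq M\#N$ is a manifold over $M$, and $H_2(\wt X)$ is an orthogonal sum of copies of $H_2(N)$. A unit vector lies in a single summand. So Theorem \ref{Thm_Main} shows that $H_2(N)$ is generated by unit vectors.

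The $K3$ surface is homeomorphic to $E_8\#E_8\#3(S^2\times S^2)$. The manifold $E_8\#E_8$ has zero Kirby--Siebenmann invariant, so its stable normal bundle is a vector bundle. Under the collapse map this pulls back to the normal bundle of $K3$, as one sees from $w_2$ and $p_1$. Connected sum with the identity of $M$ gives a smooth degree one normal map $M\#K3\to M\#E_8\#E_8$. Its kernel form is hyperbolic, so its surgery obstruction vanishes. Finally, a $d$-fold cover of the target is $M'\#2dE_8$, with $M'$ nonpositively curved, and the first assertion applies to it.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor_Exotic}]
Suppose $\cR\subset\wt X$ is of definite type, and shares its end with a smoothing $N_0$ of $N-\mathrm{pt}$. Choose a large, closed, topologically round ball $B\subset\cR$ whose boundary and exterior lie in the common end. Glue $\wt X-B$ to $N_0$ along $\cR-B$, which is homeomorphic to $S^3\times\R$. The result is a smooth manifold $W$ that agrees with $\wt X$ outside a compact set. Since $\wt X$ is contractible, $W$ is simply connected and has the intersection form of $N$. Orient $X$ and $M$ so that this form is negative definite and the homotopy equivalence has degree one. Since $\pi_2(X)=0$, Theorem \ref{Thm_Main}(2) applies. It shows that the form of $N$ is diagonal, contrary to the choice of $N$.
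\end{proof}

\end{document}
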